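\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\re}{\operatorname{Re}}

\title{Near-Optimal $H^\infty$ Model Reduction in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problem of approximating a stable linear system in the $H^\infty$ norm by a stable system of prescribed order $k$ is considered. For systems with one input or one output, it is shown that a model of order at most $k$, with error within an absolute constant of the optimum, can be computed in deterministic polynomial time. The best ratio previously known in polynomial time was $k+1$, and the exact problem is NP-hard. The algorithm can be described by a principle also seen in randomly pivoted LU: when a divisor is sampled in proportion to its squared modulus, the second moment of the error is governed by a Gram matrix. Applied to denominators, this gives a convex problem whose solution has $k$ stable and $k$ unstable poles. The main step is a proof that the unstable poles can be removed at constant cost, without adding or moving any stable pole.
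\end{abstract}

\section{Introduction}\label{sec:intro}

Model reduction replaces a stable linear system with $n$ states by one with $k\ll n$ states. In robust control the error is measured in the $H^\infty$ norm, the worst-case energy gain. After a change of variable, the transfer function of a stable system with one input and $d$ outputs is a $\C^d$-valued rational function $G$ with no poles in the closed unit disk. The systems with at most $k$ states form the set
\[
\St_k=\{p/q:\ \deg p\le k,\ \deg q\le k,\ q(z)\neq0\text{ for }|z|\le1\},
\]
where $p$ is $\C^d$-valued and $q$ is scalar. The optimal error is
\[
E_k(G)=\inf_{S\in\St_k}\|G-S\|_\infty,\qquad \|G\|_\infty=\max_{|z|=1}|G(z)|.
\]
Finding optimal models is a long-standing problem~\cite{AA04}, and the scalar case was recently shown to be NP-hard~\cite{NP26}. The ratios to $E_k(G)$ that are known to be achievable in polynomial time grow linearly with $n$~\cite{Glo84} or with $k$~\cite{Meg06,SMD08}. This leaves open whether any fixed ratio is achievable at the prescribed order. We show that one is.

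The relaxation we use has an analogue in the analysis of randomly pivoted LU (RPLU) by Gilles and Wilber~\cite{GW26}. An elimination step divides by a pivot that may be tiny. RPLU draws the pivot with probability proportional to its squared modulus, so that this division cancels in the expected Gram matrix of the residual. In rational approximation the dangerous divisor is the denominator. Take finitely many pairs $(p_l,q_l)$ of degree at most $k$. At each point $z$ of the unit circle $\T$, draw an index with probability
\begin{equation}\label{eq:sample}
\mathbb P(l\mid z)=\frac{|q_l(z)|^2}{a(z)},\qquad a=\sum_l|q_l|^2 .
\end{equation}
The same cancellation gives
\begin{equation}\label{eq:moments}
\EX\Bigl|G-\frac{p_l}{q_l}\Bigr|^2\le\frac{\sum_l|Gq_l-p_l|^2}{a},
\qquad
\EX\Bigl[\frac{p_l}{q_l}\Bigr]=\frac{\sum_lp_l\ov{q_l}}{a}=:R .
\end{equation}
We call the family \emph{$\gamma$-admissible} if
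\begin{equation}\label{eq:adm}
a>0\quad\text{and}\quad\sum_l|Gq_l-p_l|^2\le\gamma^2a\qquad\text{on }\T .
\end{equation}
These conditions are linear in the Gram matrix of the coefficients, so an admissible family can be found by convex programming. Algorithm~\ref{alg:main} takes its poles from such a family and then fits a numerator. No sampling is carried out, since only the moments~\eqref{eq:moments} are needed.

\begin{algorithm}[h]
\caption{Model reduction from a Gram matrix of denominators}\label{alg:main}
\textbf{Input:} Stable transfer function $G$; order $k$.\\
\textbf{Output:} Stable model $\hat G\in\St_k$.
\begin{algorithmic}[1]
\State Find a $\gamma$-admissible family with $\gamma$ nearly minimal \Comment{Convex for fixed $\gamma$}
\State Factor $a=|q|^2$ on $\T$, with $q\ne0$ in the closed disk \Comment{Spectral factorization}
\State Choose $p$ of degree at most $k$ to minimize $\|G-p/q\|_\infty$ \Comment{Convex}
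\State \Return $\hat G=p/q$
\end{algorithmic}
\end{algorithm}

In substance this is the algorithm of Megretski~\cite{Meg06} and of Sou, Megretski and Daniel~\cite{SMD08}, who proved the ratio $k+1$. Our contribution is its analysis. The main result (Theorem~\ref{thm:main}) is that its error is at most $385\gamma$, for all $n$, $k$ and $d$. The difficulty is that the mean $R$ is unstable: its poles come in pairs, reflected across $\T$. We prove that any such function that lies near a stable function also lies near a stable function built from its own stable poles (Theorem~\ref{thm:round}).

We also show that the algorithm can be implemented in polynomial time in the bit model, with ratio $400$ (Theorem~\ref{thm:time}). These constants have not been optimized. What matters here is that they do not depend on the order.

Section~\ref{sec:background} describes earlier guarantees. Section~\ref{sec:analysis} contains the error analysis, and Section~\ref{sec:impl} the implementation. The inequality on which everything rests is proved in Appendix~\ref{app:key}.

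\section{Background}\label{sec:background}

\subsection{Notation}
For $x,y\in\C^d$ we write $x\cdot y=\sum_ix_iy_i$, $\langle x,y\rangle=x\cdot\ov y$ and $|x|^2=\langle x,x\rangle$. Integrals over $\T$ use normalized arc length, and $\|F\|_1=\int_\T|F|$. A function is called \emph{stable} if it is analytic in a neighborhood of the closed unit disk. A trigonometric polynomial of degree $k$ is a combination of $z^{-k},\dots,z^k$. If such a polynomial is positive on $\T$, then by the Fej\'er--Riesz theorem it equals $|q|^2$ for a polynomial $q$ of degree at most $k$ with no zeros in the closed disk.

Systems with one output reduce to systems with one input by transposition. Continuous-time systems are covered by the substitution $s=(1-z)/(1+z)$, which preserves the order and the norm. Reduced models may have a feedthrough term.

\subsection{Guarantees for $H^\infty$ model reduction}

\subsubsection{Hankel singular values}
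Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of the Hankel matrix $(G_{i+j-1})_{i,j\ge1}$ of Taylor coefficients of $G$. The Hankel matrix of a model in $\St_k$ has rank at most $k$, so $E_k(G)\ge\sigma_{k+1}$. Balanced truncation has error at most $2\sum_{j>k}\sigma_j$~\cite{Enn84}, and Hankel norm approximation with a suitable constant term has error at most $\sum_{j>k}\sigma_j$~\cite{Glo84}. The resulting ratio is $n-k$. The closely related Carath\'eodory--Fej\'er method is extremely accurate for smooth functions~\cite{Tre81}.

\subsubsection{Nonconvex formulations}
Optimal models are characterized by linear matrix inequalities together with a rank constraint~\cite{KB93,Gri95}. Local optimization often finds good models. The recent method in~\cite{YOV26} is an example, and its accuracy depends on the initialization.

\subsubsection{Convex relaxations}
The methods of~\cite{Meg06,SMD08} minimize $\|G-b/a\|_\infty$ over trigonometric polynomials $b$ and $a>0$ of degree $k$. If the minimum is $\gamma$, then replacing the unstable part of $b/a$ by a constant costs at most $k\gamma$. This gives
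\[
\gamma\le E_k(G)\le(k+1)\gamma .
\]
Sootla~\cite{Soo13} obtains the same bound for a related relaxation. To our knowledge, no ratio sublinear in $k$ has been proved for a polynomial-time method, even when $d=1$.

The quadratic condition~\eqref{eq:adm} is dual to Ruttan's optimality criterion for complex Chebyshev approximation~\cite{Rut85}, which is the basis of the dual Lawson iteration~\cite{ZYYZ}. Those results certify a global optimum when there is no duality gap, and they do not impose stability.

\subsection{Bounded interpolation with prescribed poles}
For $q=1$, Theorem~\ref{thm:round} below follows from the boundedness of de la Vall\'ee Poussin means. For general $q$ it amounts to bounded interpolation, at the reflections of the zeros of $q$, by rational functions with denominator $q^2$. When the nodes form an interpolating sequence, a result of this kind is due to Vinogradov~\cite{Vin83}; see also~\cite{Dya18}. Its constant depends on the separation of the nodes. We have no control over the separation, so we need a bound that is uniform over all configurations. Our proof uses duality and Green's formula in the manner of Wolff's proof of the corona theorem~\cite[Chapter VIII]{Gar07}.

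\section{Analysis of the algorithm}\label{sec:analysis}

Let $\gamma_k(G)$ be the infimum of those $\gamma$ for which a $\gamma$-admissible family of degree at most $k$ exists. A single model $p/q\in\St_k$ is a family that is admissible with $\gamma=\|G-p/q\|_\infty$. Hence $\gamma_k(G)\le E_k(G)$.

\subsection{Near-optimality}

\begin{theorem}\label{thm:main}
Let $G$ be stable and $\C^d$-valued, and let $k\ge0$. From any $\gamma$-admissible family, steps 2 and 3 of Algorithm~\ref{alg:main} produce $\hat G\in\St_k$ with $\|G-\hat G\|_\infty\le385\gamma$. In particular,
\[
\gamma_k(G)\le E_k(G)\le385\,\gamma_k(G).
\]
\end{theorem}

The function $G$ need not be rational here. The theorem follows from a statement that makes no reference to the relaxation.

\begin{theorem}\label{thm:round}
Let $q$ be a polynomial of degree at most $k$ with no zeros in the closed disk. Let $b$ be a $\C^d$-valued trigonometric polynomial of degree at most $k$, and put $R=b/|q|^2$ on $\T$. Then, for every stable $G$,
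\[
\min_{\deg p\le k}\|R-p/q\|_\infty\le384\,\|R-G\|_\infty .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:moments}, \eqref{eq:adm} and Jensen's inequality, $\|G-R\|_\infty\le\gamma$. Moreover $R=b/|q|^2$, where $b=\sum_lp_l\ov{q_l}$ has degree at most $k$ and $q$ is the factor from step 2. Theorem~\ref{thm:round} gives a numerator $p$ with $\|G-p/q\|_\infty\le\gamma+384\gamma$, and step 3 does at least as well.
\end{proof}

Theorem~\ref{thm:round} also applies to the approximant $b/a$ of~\cite{Meg06,SMD08}. So their method, with the numerator refitted as in step 3, has ratio at most $385$ as well.

\subsection{Removing the unstable poles}

We prove Theorem~\ref{thm:round} by duality. The dual statement is the following inequality.

\begin{lemma}\label{lem:key}
Let $\Theta$ be a finite Blaschke product with $\Theta(0)=0$, and let $f,g,\varphi$ be stable and $\C^d$-valued. Then
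\begin{equation}\label{eq:key}
\Bigl|\int_\T\ov\Theta\,\varphi\cdot f\Bigr|\le384\,\|\varphi\|_\infty\,\bigl\|f+\ov{\Theta g}\bigr\|_1 .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:key}. One cannot simply estimate $\|f\|_1$ by $\|f+\ov{\Theta g}\|_1$, because the projection onto analytic functions is unbounded on $L^1$. Instead we reduce to the case $g=f$ and consider the harmonic function $V=f+\ov{\Theta f}$. Eliminating $\ov f$ between $V$ and $\ov V$ leaves the residual $x=V-\ov\Theta\,\ov V=(1-|\Theta|^2)f$. As in the analysis of RPLU, it is a weighted square of the residual that obeys a useful identity. Here that quantity is $|x|^2/|V|$. Its Laplacian is the sum of a negative term and terms controlled by the Laplacian of $|V|$.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Put $\Theta(z)=z^{k+1}\,\ov{q(1/\ov z)}\big/q(z)$. This is a Blaschke product of degree $k+1$ with $\Theta(0)=0$, and $\Theta=z^{k+1}\ov q/q$ on $\T$. Let $\mathcal K=\{p/q:\deg p\le k\}$. On $\T$ we have
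\begin{equation}\label{eq:three}
\Theta\,\ov{p/q}=\frac{z^{k+1}\ov p}{q},\qquad
\Theta R=\frac{z^{k+1}b}{q^2},\qquad
\Theta\ov R=\frac{z^{k+1}\ov b}{q^2}.
\end{equation}
Each of these extends to a stable function that vanishes at $0$. The first shows that $\mathcal K\perp\Theta H^2$ in the $\C^d$-valued Hardy space $H^2$. Counting dimensions gives $\mathcal K=H^2\ominus\Theta H^2$.

By the Hahn--Banach theorem, the distance from $R$ to $\mathcal K$ equals $|\int R\cdot d\mu|$ for some $\C^d$-valued measure $\mu$ of total variation at most $1$ that annihilates $\mathcal K$. Let $F_j$ be the Fej\'er means of $\mu$, so that $\|F_j\|_1\le1$ and $F_j\to\mu$ weakly. Let $(s_i)$ be an orthonormal basis of $\mathcal K$. The function $F_j-\sum_i(\int_\T s_i\cdot F_j)\,\ov{s_i}$ annihilates $\mathcal K$, and the correction tends to zero uniformly. It therefore suffices to prove
\begin{equation}\label{eq:dual}
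\Bigl|\int_\T R\cdot F\Bigr|\le384\,\|R-G\|_\infty\|F\|_1
\end{equation}
for rational $F$, without poles on $\T$, such that $\int_\T s\cdot F=0$ for all $s\in\mathcal K$.

Write $F=f+\ov w$ on $\T$, with $f,w$ stable and $f(0)=0$. Then $\int_\T s\cdot f=0$ for every stable $s$. Thus $w\perp\mathcal K$, so $w=\Theta g$ with $g$ stable. The third function in~\eqref{eq:three} shows that $\int_\T R\cdot\ov{\Theta g}=0$. Since also $\int_\T G\cdot f=0$,
\[
\int_\T R\cdot F=\int_\T(R-G)\cdot f=\int_\T\ov\Theta\,\varphi\cdot f,\qquad\varphi=\Theta R-\Theta G .
\]
By~\eqref{eq:three}, $\varphi$ is stable, and $\|\varphi\|_\infty=\|R-G\|_\infty$. Now~\eqref{eq:dual} follows from Lemma~\ref{lem:key}.
\end{proof}

\subsection{The gap of the relaxation}

Some loss in Theorem~\ref{thm:main} is unavoidable. The next example shows that $385$ cannot be replaced by a number below $2$.

\begin{proposition}\label{prop:gap}
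Let $0<c<1$, $m\ge1$ and $G(z)=(1-c^2)z^{m-1}/(1+cz^m)$. For every $k\ge1$,
\[
\gamma_k(G)\le1,\qquad E_k(G)\ge1+c-\frac{10\pi(k+1)}{m}.
\]
\end{proposition}

The proof is in Appendix~\ref{app:gap}.

\section{A polynomial-time implementation}\label{sec:impl}

\subsection{Bit complexity}

\begin{theorem}\label{thm:time}
Let $G=P/Q\in\St_n$ be given by polynomials with Gaussian rational coefficients, of total bit length $L$, and let $0\le k<n$. A deterministic algorithm running in time polynomial in $L$ returns $\hat G\in\St_k$ with
\[
\|G-\hat G\|_\infty\le400\,E_k(G).
\]
If $G$ has real coefficients, so does $\hat G$.
\end{theorem}

We use three standard tools.
\begin{itemize}
\item Given a separation oracle for a convex set inside a known ball, the ellipsoid method finds a point of the set or correctly reports that it contains no ball of radius $\tau$. The time is polynomial in the input size and $\log(1/\tau)$~\cite{GLS88}.
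\item Nonnegativity of a rational polynomial on the real line can be decided in polynomial time, with a rational witness when it fails. Nonzero critical values of rational functions of bit length $L$ have modulus at least $2^{-\mathrm{poly}(L)}$~\cite{BPR06}.
\item The roots of a rational polynomial can be approximated to any number of bits in polynomial time~\cite{Pan02}.
\end{itemize}
The substitution $z=(1+iu)/(1-iu)$ carries the second tool over to trigonometric polynomials on $\T$.

\begin{proof}
\emph{Normalization.} We have $\min_\T|Q|\ge2^{-\mathrm{poly}(L)}$. After scaling we may assume that $\|G\|_\infty\le1$ and $\|G'\|_\infty\le2^{\mathrm{poly}(L)}$.

Let $H=(G_{i+j-1})_{i,j=1}^n$. Its rank is the minimal order of $G$. If that rank is at most $k$, return $G$ in lowest terms. Otherwise $E_k:=E_k(G)\ge\sigma_{k+1}(H)\ge2^{-\mathrm{poly}(L)}$, because $H$ is a rational matrix of polynomial bit length. Fix a rational $\varepsilon\le E_k/100$ of polynomial bit length.

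\emph{A well-conditioned competitor.} Choose $S\in\St_k$ with $\|G-S\|_\infty\le E_k+\varepsilon/2$. Choose $r=1-2^{-\mathrm{poly}(L)}$ with $(1-r)\|G'\|_\infty\le\varepsilon/2$. By the maximum principle, $S(rz)=p_*(z)/q_*(z)$ is within $E_k+\varepsilon$ of $G$. The zeros of $q_*$ have modulus at least $1/r$. Scaling so that $\|q_*\|_\infty=1$, we get
\[
|q_*|\ge\eta:=\bigl((1-r)/2\bigr)^k\quad\text{on }\T,\qquad\|p_*\|_\infty\le3 .
\]

\emph{Step 1.} Let $c_l\in\C^{(k+1)(d+1)}$ list the coefficients of $(p_l,q_l)$, and put $X=\sum_lc_lc_l^*$. Every positive semidefinite matrix $X$ arises in this way. The functions $a_X=\sum_l|q_l|^2$ and $e_X=\sum_l|Gq_l-p_l|^2$ depend linearly on $X$. Define the convex set
\[
\mathcal C_\gamma=\{X\succeq0:\ \tr X\le11,\quad a_X\ge\eta^2\ \text{ and }\ e_X\le\gamma^2a_X\ \text{ on }\T\}.
\]
After multiplication by $|Q|^2$, the conditions on $\T$ say that two trigonometric polynomials are nonnegative. So $\mathcal C_\gamma$ has a polynomial-time separation oracle.

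Suppose that $\gamma\ge E_k+2\varepsilon$. The Gram matrix $X_*$ of the single pair $(p_*,q_*)$ has $\tr X_*\le10$ and $\gamma^2a_{X_*}-e_{X_*}\ge\varepsilon^2\eta^2$. Put $\tau=\varepsilon^2\eta^2/((k+1)(d+1))$. If $0\preceq Y\preceq\tau I$, then both $\tr Y$ and $e_Y$ are at most $\varepsilon^2\eta^2$, so $X_*+Y\in\mathcal C_\gamma$. Hence $\mathcal C_\gamma$ contains a ball of radius $\tau/2$, and the ellipsoid method finds a point in it.

Bisection over the multiples of $\varepsilon$ in $[0,1+3\varepsilon]$ now yields a value $\gamma\le E_k+3\varepsilon$ and a rational matrix $X\in\mathcal C_\gamma$.

\emph{Step 2.} Let $a_X=|q|^2$ as in Algorithm~\ref{alg:main}, so that $|q|\ge\eta$ on $\T$. By root finding, compute a polynomial $\tilde q$ of degree at most $k$, with Gaussian rational coefficients, such that $\|q-\tilde q\|_\infty\le\varepsilon\eta/500$. By Rouch\'e's theorem, $\tilde q$ has no zeros in the closed disk. Theorem~\ref{thm:main} provides $p$ with $\|G-p/q\|_\infty\le385\gamma$. Then $\|p/q\|_\infty\le400$, and so $\|p/q-p/\tilde q\|_\infty\le\varepsilon$.

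\emph{Step 3.} The function $p\mapsto\|G-p/\tilde q\|_\infty$ is convex, with Lipschitz constant $2^{\mathrm{poly}(L)}$. Its sublevel set at height $\gamma'$ is described by $|P\tilde q-Qp|^2\le\gamma'^2|Q\tilde q|^2$ on $\T$, so it has a separation oracle of the same kind. Minimizing to accuracy $\varepsilon$ gives a model with error at most
\[
385\gamma+2\varepsilon\le385E_k+1157\varepsilon\le400E_k .
\]

\emph{Real systems.} If $G$ has real coefficients, then $\mathcal C_\gamma$ is closed under entrywise conjugation, so we may replace $X$ by its real part. Then $q$ and $\tilde q$ can be taken real. Replacing the coefficients of $p$ by their real parts does not increase the error.
\end{proof}

\subsection{Several inputs and outputs}

Let $G$ be a matrix whose smaller dimension is $\ell$, and measure errors in the spectral norm. A model with $k$ states has a common denominator of degree at most $k$. Conversely, a model with such a denominator needs at most $\ell k$ states. The Frobenius and spectral norms differ by a factor of at most $\sqrt\ell$. Applying Theorem~\ref{thm:time} to the vector of entries of $G$ therefore gives a stable model with at most $\ell k$ states, whose error is at most $400\sqrt\ell$ times the optimum for $k$ states. For $\ell>1$ this does not preserve the prescribed order.

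\section{Conclusion}

We have shown that $H^\infty$ model reduction, for systems with one input or one output, can be solved to within an absolute constant in polynomial time and without enlarging the order. Weighting denominators by their squared modulus gives a convex problem. Its value determines the optimal error up to a constant, and its solution supplies poles that are good enough.

Three questions are left by this analysis. The best constant in Theorem~\ref{thm:main} lies between $2$ and $385$, and our bound improves numerically on $k+1$ only for large $k$. The proof does not cover frequency-weighted norms. Finally, it does not give a constant ratio at the prescribed order when there are both several inputs and several outputs. That case seems to call for a different relaxation.

\appendix
\numberwithin{equation}{section}
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:key}}\label{app:key}

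Let $\partial$ and $\db$ be the Wirtinger derivatives. For a function $U$ on the unit disk, put
\[
\Lambda(U)=\frac2\pi\iint_{|z|<1}U(z)\log\frac1{|z|}\,dA(z).
\]
If $U$ is smooth on the closed disk, Green's formula reads
\begin{equation}\label{eq:green}
\int_\T U-U(0)=\Lambda(\partial\db U).
\end{equation}

\paragraph{Step 1: Symmetrization.}
We will prove the following claim, for every dimension $d$.

\medskip\noindent\emph{Claim. If $f,\varphi$ are stable, $\|\varphi\|_\infty\le1$, and $V=f+\ov{\Theta f}$ has no zeros in the closed disk, then}
\begin{equation}\label{eq:claim}
\Bigl|\int_\T\ov\Theta\,\varphi\cdot f\Bigr|\le271\,\|V\|_1 .
\end{equation}

To deduce the lemma, let $F=f+\ov{\Theta g}$ and $\nu>0$, and set
\[
\tilde f=\Bigl(\frac{f+g}2,\ \frac{f-g}{2i},\ \nu,\ i\nu\Bigr),\qquad\tilde\varphi=(\varphi,\ i\varphi,\ 0,\ 0).
\]
Then $\tilde\varphi\cdot\tilde f=\varphi\cdot f$ and $|\tilde\varphi|=\sqrt2\,|\varphi|$. The last two entries of $\tilde V=\tilde f+\ov{\Theta\tilde f}$ are $\nu(1+\ov\Theta)$ and $i\nu(1-\ov\Theta)$, so $\tilde V$ never vanishes. On $\T$ its first two blocks are $(F+\ov{\Theta F})/2$ and $(F-\ov{\Theta F})/(2i)$. Hence $|\tilde V|^2=|F|^2+4\nu^2$ on $\T$. Apply the claim and let $\nu\to0$. Since $271\sqrt2<384$, this gives~\eqref{eq:key}.

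\paragraph{Step 2: First derivatives.}
In the setting of the claim, write
\[
\rho=|\Theta|,\quad t=1-\rho^2,\quad\theta=|\Theta'|,\quad h=|V|,\quad M=\int_\T h,\quad x=V-\ov\Theta\,\ov V=tf .
\]
The function $h$ is smooth and positive on the closed disk, and
\begin{equation}\label{eq:hf}
(1-\rho)|f|\le h\le(1+\rho)|f|.
\end{equation}
In particular $f$ has no zeros. Define
\[
\lambda=\frac{\partial h}h,\qquad
\alpha=\partial V-\lambda V,\qquad
\beta=\partial\ov V-\lambda\ov V,\qquad
u=\alpha-\ov\Theta\beta,\qquad
v=\beta-\Theta\alpha ,
\]
and the two densities
\[
A=\partial\db h,\qquad B=\frac{t\,\theta^2|f|^2}h .
\]

Differentiating $h^2=V\cdot\ov V$ gives $2h^2\lambda=\langle\partial V,V\rangle+\langle\partial\ov V,\ov V\rangle$. This says that $(\alpha,\beta)$ is orthogonal to $(V,\ov V)$. Since $V$ is harmonic,
\[
2hA+2|\lambda|^2h^2=\partial\db(h^2)=|\partial V|^2+|\partial\ov V|^2=|\alpha|^2+|\beta|^2+2|\lambda|^2h^2 .
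\]
The map $(\alpha,\beta)\mapsto(u,v)$ has norm $1+\rho$. Therefore
\begin{equation}\label{eq:A}
|\alpha|^2+|\beta|^2=2hA,\qquad|u|^2+|v|^2\le2(1+\rho)^2hA .
\end{equation}
Thus $A\ge0$, and~\eqref{eq:green} gives
\begin{equation}\label{eq:LA}
\Lambda(A)=M-h(0)\le M .
\end{equation}

Differentiating $x=V-\ov\Theta\,\ov V$ gives
\begin{equation}\label{eq:dx}
\partial x=\lambda x+u,\qquad
\db x=\ov\lambda x+\ov v-\ov{\Theta'}\,\ov V,\qquad
\partial\db x=-\ov{\Theta'}\,(\lambda\ov V+\beta).
\end{equation}
Finally, $\partial V=f'$ and $\partial\ov V=(\Theta f)'$, so $\partial\ov V-\Theta\,\partial V=\Theta'f$. In our notation this is
\begin{equation}\label{eq:constraint}
\lambda\ov x=\Theta'f-v .
\end{equation}

\paragraph{Step 3: The weighted square of the residual.}
Let $W=|x|^2/h$. We have $\db(1/h)=-\ov\lambda/h$ and $\partial\db(1/h)=2|\lambda|^2/h-A/h^2$. The product rule then gives
\[
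h\,\partial\db W=|\partial x-\lambda x|^2+|\db x-\ov\lambda x|^2+2\re\langle\partial\db x,x\rangle-WA .
\]
By~\eqref{eq:dx} and~\eqref{eq:constraint}, the first three terms are
\begin{align*}
|\partial x-\lambda x|^2&=|u|^2,\\
|\db x-\ov\lambda x|^2&=|v|^2-2\re\bigl(\ov{\Theta'}\,\ov V\cdot v\bigr)+\theta^2h^2,\\
2\re\langle\partial\db x,x\rangle&=-2\re\bigl(\ov{\Theta'}\,\beta\cdot\ov x\bigr)-2\theta^2\re(\ov V\cdot f)+2\re\bigl(\ov{\Theta'}\,\ov V\cdot v\bigr).
\end{align*}
The terms containing $\ov V\cdot v$ cancel. Also $h^2-2\re(\ov V\cdot f)=|V-f|^2-|f|^2=-t|f|^2$. We arrive at the identity
\begin{equation}\label{eq:identity}
h\,\partial\db W=|u|^2+|v|^2-2\re\bigl(\ov{\Theta'}\,\beta\cdot\ov x\bigr)-hB-WA .
\end{equation}
The cross term has modulus at most
\[
2t\theta|f||\beta|\le\tfrac12t\theta^2|f|^2+2t|\beta|^2\le\tfrac12hB+4t\,hA .
\]
Using~\eqref{eq:A} and dropping $-WA\le0$, we get
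\[
\partial\db W\le\bigl(2(1+\rho)^2+4t\bigr)A-\tfrac12B=\bigl(8-2(1-\rho)^2\bigr)A-\tfrac12B\le8A-\tfrac12B .
\]
Now $W=0$ on $\T$, and $W(0)=h(0)$ because $\Theta(0)=0$. So~\eqref{eq:green} and~\eqref{eq:LA} give $-h(0)\le8(M-h(0))-\frac12\Lambda(B)$. Hence
\begin{equation}\label{eq:LB}
\Lambda(B)\le16M .
\end{equation}

\paragraph{Step 4: The derivative of $\varphi$.}
Let $K=tW=t^3|f|^2/h$. This function is smooth on the closed disk, positive inside, and zero on $\T$. In the open disk put $\psi=\varphi'+(\partial\log K)\varphi$. Expanding both sides shows that
\begin{equation}\label{eq:K}
\partial\db\bigl(K|\varphi|^2\bigr)=K|\psi|^2+K|\varphi|^2\,\partial\db\log K .
\end{equation}
We have $\partial\db\log t=-\theta^2/t^2$, $\partial\db\log|f|^2\ge0$ and $\partial\db\log h=A/h-|\lambda|^2$. By~\eqref{eq:hf}, $K/h\le t(1+\rho)^2\le27/16$. Consequently
\[
-K\,\partial\db\log K\le\frac{3K\theta^2}{t^2}+\frac Kh\,A\le3B+2A .
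\]
The maximum principle gives $|\varphi|\le1$ in the disk, and~\eqref{eq:green} gives $\Lambda(\partial\db(K|\varphi|^2))=-K(0)|\varphi(0)|^2\le0$. So~\eqref{eq:K}, \eqref{eq:LA} and~\eqref{eq:LB} imply
\begin{equation}\label{eq:LK}
\Lambda\bigl(K|\psi|^2\bigr)\le3\Lambda(B)+2\Lambda(A)\le50M .
\end{equation}

We also need $\partial\log K$ explicitly. Since $x=tf$, we have $\db x=-\Theta\ov{\Theta'}x/t$. Together with $\partial x=\lambda x+u$, this gives
\[
\partial\log|x|^2=\lambda+\frac{\langle u,x\rangle}{|x|^2}-\frac{\ov\Theta\Theta'}t .
\]
As $K=t|x|^2/h$, it follows that
\begin{equation}\label{eq:logK}
\partial\log K=\frac{\langle u,x\rangle}{|x|^2}-\frac{2\ov\Theta\Theta'}t .
\end{equation}

\paragraph{Step 5: The pairing.}
Let $\chi$ be the polynomial defined by $s\chi(s)=1-(1-s)^4$, and put
\[
J=\ov\Theta\,\chi(|\Theta|^2)\,\varphi\cdot f .
\]
Then $J(0)=0$, and $J=\ov\Theta\,\varphi\cdot f$ on $\T$. Moreover $\db J=4\ov{\Theta'}\,t^3\varphi\cdot f=4\ov{\Theta'}\,t^2\varphi\cdot x$. By~\eqref{eq:green},
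\begin{equation}\label{eq:pair}
\int_\T\ov\Theta\,\varphi\cdot f=4\Lambda\bigl(\ov{\Theta'}\,\partial(t^2\varphi\cdot x)\bigr).
\end{equation}
Substitute $\varphi'=\psi-(\partial\log K)\varphi$, and use~\eqref{eq:dx} and~\eqref{eq:logK}. The terms containing $\ov\Theta\Theta'$ cancel, leaving
\[
\partial(t^2\varphi\cdot x)=t^2\Bigl[\psi\cdot x+\lambda\,\varphi\cdot x+\varphi\cdot\Bigl(u-\frac{\langle u,x\rangle}{|x|^2}\,x\Bigr)\Bigr].
\]
The vector in parentheses is an orthogonal projection of $u$, and $|\lambda||x|\le\theta|f|+|v|$ by~\eqref{eq:constraint}. Therefore
\[
\theta\,\bigl|\partial(t^2\varphi\cdot x)\bigr|\le t^3\theta|f||\psi|+t^2\theta^2|f|+t^2\theta\,(|u|+|v|).
\]
Put $\omega=th/|f|$. By~\eqref{eq:hf}, $\omega\le t(1+\rho)\le32/27<6/5$. The first two terms on the right are exactly
\[
t^3\theta|f||\psi|=\omega\sqrt B\,\sqrt K\,|\psi|,\qquad t^2\theta^2|f|=\omega B .
\]
For the third, \eqref{eq:A} gives $|u|+|v|\le2(1+\rho)\sqrt{hA}$. Since $t(1+\rho)^2\le27/16<9/4$,
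\[
t^2\theta\,(|u|+|v|)\le2(1+\rho)\sqrt t\;\omega\sqrt{AB}\le3\omega\sqrt{AB}.
\]
Insert these bounds into~\eqref{eq:pair}. The Cauchy--Schwarz inequality, with~\eqref{eq:LA}, \eqref{eq:LB} and~\eqref{eq:LK}, yields
\[
\Bigl|\int_\T\ov\Theta\,\varphi\cdot f\Bigr|\le4\cdot\frac65\Bigl(\sqrt{16\cdot50}+16+3\sqrt{16}\Bigr)M<271M .
\]
This proves~\eqref{eq:claim}, and with it the lemma.\qed

\subsection{Proof of Proposition~\ref{prop:gap}}\label{app:gap}

The function $\Phi=zG+c=(z^m+c)/(1+cz^m)$ has modulus $1$ on $\T$. So the single pair $(p,q)=(-c,z)$ is $1$-admissible, and $\gamma_k(G)\le1$.

Since $\|G\|_\infty\le2$, it is enough to consider $S\in\St_k$ with $\|G-S\|_\infty\le2$. Put $w=zS+c$. Then $|G-S|=|\Phi-w|$ on $\T$, $\|w\|_\infty\le5$, and $w$ has degree at most $k+1$. Spijker's lemma~\cite{Spi91} states that a rational function $w$ of degree $j$ maps $\T$ to a curve of length at most $2\pi j\|w\|_\infty$. Here the length is at most $10\pi(k+1)$.

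Divide $\T$ into $m$ equal closed arcs $I$. On each of them $\Phi$ takes every value of modulus $1$. Evaluate at a point where $\Phi$ points opposite to a value of $w$ of largest modulus on $I$. This gives
\[
\|G-S\|_\infty\ge1+\max_I|w|-\operatorname{length}\bigl(w(I)\bigr),
\]
where the length is counted with multiplicity. Average over the arcs and use $\int_\T|w|\ge|w(0)|=c$.\qed

\end{document}
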